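# THE SHARP THRESHOLD FOR GLOBAL WELL-POSEDNESS OF THE FOCUSING CUBIC NLS ON $\mathbb R\times\mathbb T^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact kinetic energy threshold for global existence for the focusing cubic Schrödinger equation on $\mathbb R\times\mathbb T^3$. Yu, Yue and Zhao showed that solutions staying uniformly below the Euclidean ground state are global. We prove that the endpoint is admissible and that no larger constant is. The second statement rests on a construction of finite time type II blow-up at the scale $t/|\log t|$, which also works on $\mathbb R^4$. As a further consequence, the Kenig–Merle criterion fails on $\mathbb R\times\mathbb T^3$, even for arbitrarily small mass.

## 1. Introduction

We consider the focusing, energy-critical nonlinear Schrödinger equation (NLS) on the waveguide $\mathcal M=\mathbb R\times\mathbb T^3$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$:
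$$(i\partial_t+\Delta)u=-|u|^2u,\qquad u(0)=u_0\in H^1(\mathcal M).\tag{1.1}$$
Its solutions conserve
$$\text{Mass:}\quad M(u)=\int|u|^2dx,\qquad\qquad\text{Energy:}\quad E(u)=\int\frac12|\nabla u|^2-\frac14|u|^4\,dx.$$
The Euclidean ground state is $W(x)=(1+|x|^2/8)^{-1}$, $x\in\mathbb R^4$. Its norms and its energy are always taken on $\mathbb R^4$. We record scale and phase in one complex parameter:
$$W_z(x)=\frac{e^{i\theta}}{\lambda}W\Big(\frac x\lambda\Big)=\frac{8z}{8|z|^2+|x|^2},\qquad z=\lambda e^{i\theta}\neq0 .$$

On Euclidean spaces, scattering below the ground state is due to Kenig–Merle [16] for radial data, and to Killip–Visan [17], Dodson [5] and Su–Zhao [27] in general. See [6, 23] for solutions at the ground state energy. On $\mathcal M$, the defocusing problem was solved by Ionescu–Pausader [10]. For (1.1), Yu, Yue and Zhao [29] proved that a solution with maximal lifespan $I$ is global if
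$$\sup_{t\in I}\|\nabla u(t)\|_2<\|\nabla W\|_2.\tag{1.2}$$
They also gave conditions on the data. Let $C_4=\|\nabla W\|_2^{-1/2}$ be the sharp Sobolev constant of $\mathbb R^4$ [1, 28]. Fix $c_*>0$ such that $\|f\|_4\le C_4\|f\|_{H^1_*}$ on $\mathcal M$, where $\|f\|_{H^1_*}^2=\|\nabla f\|_2^2+c_*\|f\|_2^2$. One of their sufficient conditions is
$$\|u_0\|_{H^1_*}<\|\nabla W\|_2,\qquad E(u_0)+\tfrac{c_*}2M(u_0)<E(W).\tag{1.3}$$
Analogues on tori were obtained by Yue [30], Kwak [21] and Chen–Wang [4]. See Luo [22] for $\mathbb R^d\times\mathbb T$.

On $\mathbb R^4$ the stationary solution $W$ shows that the threshold is sharp for scattering. It says nothing about sharpness for global existence, which requires a solution that blows up in finite time with kinetic energy close to that of $W$. Such type II solutions were constructed on $\mathbb R^3$ by Schmid [26] and T. Kim [20]. We know of no earlier example in dimension four.

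Our first two results identify the optimal form of (1.2).

**Theorem 1.1** (Global well-posedness up to the threshold). *Let $u$ solve (1.1) with maximal lifespan $I=(T_-,T_+)$. Each of the following conditions implies $T_+=\infty$.*

**Part (i)** $\displaystyle\limsup_{t\to T_+}\|\nabla u(t)\|_2\le\|\nabla W\|_2$.

**Part (ii)** *For some $r>0$,* $\displaystyle\limsup_{t\to T_+}\sup_{x\in\mathcal M}\|\nabla u(t)\|_{L^2(B(x,r))}<\|\nabla W\|_2$.

*The same holds backward in time. In particular, equality may be allowed in (1.2).*

**Theorem 1.2** (Sharpness). *For every $\varepsilon>0$ there is a solution of (1.1), with maximal lifespan $I=(T_-,T_+)$, such that*
$$T_+<\infty,\qquad M(u)<\varepsilon,\qquad\sup_{t\in I}\|\nabla u(t)\|_2<\|\nabla W\|_2+\varepsilon .$$

The singularity is described by the next theorem, in which we place it at $t=0$ and approach it from the right. Here $\chi$ is a cutoff equal to $1$ near the origin, and *even* means invariant under $x\mapsto-x$.

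**Theorem 1.3** (Blow-up with a prescribed profile). *Let $\phi\in H^5(\mathcal M)$ be even with $\phi(0)\ne0$. There is a solution $u$ of the equation in (1.1) with $T_-=0$ such that, as $t\downarrow0$,*
$$\|u(t)-\phi-\chi W_{z(t)}\|_{H^1}=O(t^{1/2}),\qquad z(t)=\frac{i\,\phi(0)\,t}{2|\log t|}\Big(1+O\big(|\log t|^{-1/2}\big)\Big).$$

**Corollary 1.4** (Conditions on the data).

**Part (i)** *The solution is global if (1.3) holds with $\le$ in both inequalities.*

**Part (ii)** *For every $\varepsilon>0$ there is $u_0\in H^1(\mathcal M)$ with*
$$M(u_0)<\varepsilon,\qquad\|u_0\|_{H^1_*}<\|\nabla W\|_2,\qquad E(u_0)<E(W),$$
*whose solution blows up in finite time. Thus in the second inequality of (1.3) one can neither drop the mass term nor increase the constant $E(W)$.*

**Remark 1.5.** Theorems 1.2 and 1.3 also hold on $\mathbb R^4$; see Remark 6.2. We do not treat profiles $\phi$ without symmetry, and we do not know whether $\limsup$ can be replaced by $\liminf$ in Theorem 1.1.

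We now describe the three main ingredients and their relation to earlier work.

**(1) Ancient Euclidean limits.** For Theorem 1.1 we use no profile decomposition. We rescale at the first time of concentration and show, by a kernel estimate, that the limit has no incoming radiation. The use of weak limits and their scattering states is close to Kwak [21].

**(2) Construction from the blow-up time.** We prescribe the profile and combine energy conservation, a shooting argument and a weak limit, following Jendrej [11]; see also [13, 19]. The control of the phase by a localized virial correction comes from Jendrej's two-bubble construction [12] in dimensions $d\ge7$. Its extension to $d=6$ by Jendrej–Li–Xu [14] uses corrected modulation parameters and tracks how coercivity depends on the orthogonality conditions. We do both as well.

**(3) A non-exact modulation equation.** Since $W\notin L^2(\mathbb R^4)$, the parameter $z$ formally obeys
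$$4\log(\sqrt t/|z|)\,\dot z=i\phi(0).$$
The left side is not a time derivative, and the available pointwise bound on $\dot z$ is too large by a power of $t$. We prove, by induction on time scales, that $z$ has Hölder regularity $\frac12$ with a logarithmic gain. This is just enough to integrate the equation by dyadic Riemann sums, as in Young integration.

The paper is organized as follows. Section 2 collects preliminaries, and Section 3 proves Theorem 1.1. In Section 4 we trap solutions near the ground state, and in Section 5 we find the law of $z$. Section 6 completes the proofs of Theorems 1.2 and 1.3 and of Corollary 1.4.

## 2. Preliminaries

### 2.1. Notations

We write $F(u)=|u|^2u$, $\langle f,g\rangle=\operatorname{Re}\int f\bar g$, and $\|\cdot\|_p$ for spatial $L^p$ norms. For dyadic $N\geq1$, $P_{\le N}$ and $P_N$ are the Littlewood–Paley projections of [10]; the symbol of $P_{\leq N}$ is a product of one-dimensional cutoffs. The homogeneous projections on $\mathbb R^4$ are denoted $\dot P_N$.

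Fix a smooth radial $\chi:\mathbb R^4\to[0,1]$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$, such that $\chi^c=(1-\chi^2)^{1/2}$ is smooth. Put $\chi_R=\chi(\cdot/R)$. We regard the ball $\{|x|\le2\}$ as a subset of both $\mathcal M$ and $\mathbb R^4$.

### 2.2. Ground state structure on $\mathbb R^4$

Dodson [5] excluded nonzero almost periodic solutions with $\sup_t\|\nabla v\|_2<\|\nabla W\|_2$. Together with the reduction to such solutions in [17], this gives the following.

**Theorem 2.1** ([5, 17]). *Let $v$ be a strong $\dot H^1$ solution of the focusing cubic NLS on $J\times\mathbb R^4$ with $\sup_J\|\nabla v\|_2<\|\nabla W\|_2$. Then $v\in L^6(J\times\mathbb R^4)$. In particular, if $J=(-\infty,0]$, then $e^{-is\Delta}v(s)$ converges in $\dot H^1$ as $s\to-\infty$.*

Let $\Lambda=1+y\cdot\nabla$. Then $(\Lambda+1)W=2W^2$ and $\kappa:=\int W^3=32\pi^2$. For $r\ge1$,
$$\ell(r):=-\int\chi_rW\Lambda W=4\kappa\log r+O(1),\qquad|r\ell'(r)|\lesssim1.\tag{2.1}$$
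Define
$$\mathcal Lg=-\Delta g-W^2(2g+\bar g),\qquad\mathcal Q(g)=\langle\mathcal Lg,g\rangle,\qquad\mathcal N(g)=W(2|g|^2+g^2),$$
so that $-\Delta(W+g)-F(W+g)=\mathcal Lg-\mathcal N(g)-F(g)$.

We use these facts about even functions in $\dot H^1(\mathbb R^4)$; see [25] and [6].

- The kernel of $\mathcal L$ is $\mathcal K=\operatorname{span}_{\mathbb R}\{iW,\Lambda W\}$. It is $\dot H^1$-orthogonal to $W$.
- $\mathcal Q(W)<0$, and $\mathcal Q(g)\gtrsim\|\nabla g\|_2^2$ if $g$ is $\dot H^1$-orthogonal to $W$ and $\mathcal K$.
- There are $\nu>0$ and nonzero radial Schwartz functions $\mathcal Y_\pm$ with $-i\mathcal L\mathcal Y_\pm=\pm\nu\mathcal Y_\pm$.

Let $\rho(g)=\operatorname{dist}_{\dot H^1}(g,\mathcal K)$ and $a_\pm(g)=\langle g,\mathcal L\mathcal Y_\mp\rangle$.

**Lemma 2.2.** *One can normalize $\mathcal Y_\pm$ so that $\langle\mathcal L\mathcal Y_+,\mathcal Y_-\rangle=1$ and $\langle\nabla W,\nabla\mathcal Y_+\rangle<0$. For even $g$, set $g'=g-a_+\mathcal Y_+-a_-\mathcal Y_-$. Then*
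$$\mathcal Q(g)=2a_+a_-+\mathcal Q(g'),\qquad\mathcal Q(g')\gtrsim\rho(g')^2,\qquad\mathcal Q(g)\ge c\rho(g)^2-C(a_+^2+a_-^2).\tag{2.2}$$

*Proof of Lemma 2.2.* Modulo $\mathcal K$, the form $\mathcal Q$ is nondegenerate of index one, and $\mathcal Y_\pm$ are independent isotropic vectors. Hence $\langle\mathcal L\mathcal Y_+,\mathcal Y_-\rangle\ne0$, and $\mathcal Q$ is positive on the $\mathcal Q$-orthogonal complement of their span. It is coercive there because it is a compact perturbation of $\|\nabla g\|_2^2$. Finally, $\mathcal Y_+$ is not orthogonal to $W$, since it is isotropic and not in $\mathcal K$. □

### 2.3. Function spaces and local theory

We use the spaces $X^s\hookrightarrow Y^s\hookrightarrow L^\infty H^s$ of Herr–Tataru–Tzvetkov [8, 9]. Solutions belong to $C(J;H^1)\cap X^1(J)$ on compact intervals $J$. For $|J|\le1$, let
$$\|u\|_{Z(J)}^4=\sum_NN^2\|P_Nu\|_{L^4(J\times\mathcal M)}^4.$$
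The following results do not depend on the sign of the nonlinearity.

**Proposition 2.3** ([8, 9], [10, Sections 2 and 3]). *Let $|J|\le1$.*

**(a)** *For $p>18/5$, $\|P_Nu\|_{L^p(J\times\mathcal M)}\lesssim N^{1-6/p}\|P_Nu\|_{X^1}$. In particular, $X^1$ embeds in $Z$ and in $L^6_{t,x}$.*

**(b)** *For some $c>0$ and all $N_1\ge N_2$,*
$$\|P_{N_1}u\,P_{N_2}v\|_{L^2_{t,x}}\lesssim(N_2/N_1+1/N_2)^c\|P_{N_1}u\|_{Y^0}\|P_{N_2}v\|_{Y^1}.$$

**(c)** *For $f\in L^1L^2$, the Duhamel integral of $f$ has $X^0$ norm at most $C\sup_{\|v\|_{Y^0}\le1}|\iint f\bar v|$.*

**(d)** *If $0\in J$, $\|u_0\|_{H^1}\le E_0$ and $\|e^{it\Delta}u_0\|_{Z(J)}$ is small enough in terms of $E_0$ and $\gamma>0$, then a unique solution exists on $J$ and $\|u-e^{it\Delta}u_0\|_{X^1(J)}\le\gamma$. Solutions depend continuously on their data in $H^1$.*

**(e)** *If a solution satisfies $\|u\|_{Z(J)}+\|u\|_{L^\infty(J;H^1)}\le E_0$, then $\|u\|_{X^1(J)}\le C(E_0)$ and $u$ extends to a neighborhood of $\bar J$.*

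The next lemma will allow us to take weak limits of solutions.

**Lemma 2.4.** *Given $E_0,\gamma>0$, there is $\gamma'>0$ such that for each $N$ the following holds with some $\tau>0$. If $\|u_0\|_{H^1}\le E_0$ and $\|P_{>N}u_0\|_{H^1}\le\gamma'$, then $u$ exists on $J=[-\tau,\tau]$ and*
$$\|u-e^{it\Delta}P_{\le N}u_0\|_{X^1(J)}\le\gamma.$$
*Any two such solutions satisfy $\|u-\tilde u\|_{L^\infty(J;L^2)}\lesssim\|u_0-\tilde u_0\|_2$.*

*Proof of Lemma 2.4.* We may assume that $\gamma$ is small. The first claim follows from (d), because $\|e^{it\Delta}u_0\|_{Z(J)}\lesssim\gamma'+(\tau N^2)^{1/4}E_0$.

Next, (b) implies $\|fr\|_{L^2_{t,x}}\lesssim\|f\|_{Y^0}\|r\|_{Y^1}$. Indeed, for separated frequencies one sums (b) over the lower frequency and uses orthogonality in the higher one. For comparable frequencies one uses Cauchy–Schwarz.

Put $h=u-\tilde u$ and $r=u-e^{it\Delta}P_{\le N}u_0$, and define $\tilde r$ likewise. By Bernstein's inequality,
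$$|F(u)-F(\tilde u)|\lesssim|h|\,(N^2E_0^2+|r|^2+|\tilde r|^2).$$
So (c) gives $\|h\|_{X^0}\lesssim\|h(0)\|_2+(\tau N^2E_0^2+\gamma^2)\|h\|_{X^0}$, and the last term can be absorbed. □

## 3. Global well-posedness at the threshold

### 3.1. A kernel estimate

**Lemma 3.1.** *Let $u$ be a solution bounded in $H^1$ on $[t_*,T)$, with $T-t_*\le1$. Let $m\in C_c^\infty(\mathbb R^4\setminus\{0\})$ and $S\ge1$. Then*
$$\limsup_{N\to\infty}\ \sup_{t_*+SN^{-2}\le t<T}N^{-1}\big\|m(D/N)e^{iSN^{-2}\Delta}u(t-SN^{-2})\big\|_\infty\lesssim_{m,u}S^{-1}.$$

*Proof of Lemma 3.1.* Let $K_N(t)$ be the kernel of $e^{it\Delta}P_{\le N}$. It is a product of four one-dimensional kernels, and the one on $\mathbb R$ is $O(t^{-1/2})$. By Dirichlet's theorem there are coprime $a\geq0$ and $1\le q<N$ with $|\frac t{2\pi}-\frac aq|\le\frac1{Nq}$. By [2] (see [18, Lemma 2.2]), each periodic factor is then
$$O\Big(Nq^{-1/2}\big(1+N|\tfrac t{2\pi}-\tfrac aq|^{1/2}\big)^{-1}\Big).$$
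If $a=0$, this gives $\|K_N(t)\|_\infty\lesssim t^{-2}$. If $a\ge1$, then $t\simeq a/q$, and the integral of $\|K_N\|_\infty$ over the corresponding arc is $O((q/a)^{1/2}Nq^{-3/2})$. Therefore
$$N^{-2}\int_{SN^{-2}}^1\|K_N(t)\|_\infty\,dt\lesssim\frac1S+\frac1N\sum_{q<N}\sum_{1\le a\le q}\frac1{q\sqrt a}\lesssim S^{-1}+N^{-1/2}.$$

Since $m$ vanishes near $0$, we have $\|m(D/N)e^{it\Delta}f\|_\infty\lesssim_mN^{-1}\|K_{CN}(t)\|_\infty\|\nabla f\|_1$ with $C=C(m)$. Also $\|\nabla F(u)\|_1\lesssim\|u\|_{H^1}^3$. Now use Duhamel's formula on $[t_*,t-SN^{-2}]$. The nonlinear term contributes $O(S^{-1}+N^{-1/2})$. The linear term contributes $O(\|m(D/N)u(t_*)\|_{H^1})=o(1)$ by Bernstein's inequality. □

### 3.2. Concentration of kinetic energy

**Proposition 3.2.** *Suppose that $T_+<\infty$ and that $u$ is bounded in $H^1$ near $T_+$. Then for every $f\in H^1(\mathcal M)$ and $r>0$,*
$$K:=\limsup_{t\to T_+}\sup_x\|\nabla(u(t)-f)\|_{L^2(B(x,r))}\ge\|\nabla W\|_2 .$$

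*Proof of Proposition 3.2.* Assume $K<\|\nabla W\|_2$. We work on $[t_*,T_+)$ with $T_+-t_*\le1$.

**Step 1: First times of concentration.** Set $\Theta_{N_0}(t)=\sup_{N\ge N_0}N^{-1}\|P_Nu(t)\|_\infty$. This function is continuous in $t$. As $N_0\to\infty$, it tends to $0$ uniformly on compact subsets of $[t_*,T_+)$.

By Proposition 2.3(e), there are intervals $J_n$ shrinking to $T_+$ with $\|u\|_{Z(J_n)}=1$ and $\|u\|_{X^1(J_n)}\lesssim_u1$. Interpolating between (a) with $p=15/4$ and $L^\infty$ gives
$$1=\|u\|_{Z(J_n)}^4\lesssim_uN_0^2|J_n|+\sup_{J_n}\Theta_{N_0}^{1/4}.$$
Hence $\sup_t\Theta_{N_0}(t)\ge c_0>0$ for all $N_0$.

Fix a small $\gamma\in(0,c_0)$. For large $n$, let $t_n$ be the first time at which $\Theta_{2^n}=\gamma$. Then $t_n\to T_+$. Choose $N_n\ge2^n$ and $x_n$ with $|P_{N_n}u(t_n,x_n)|\ge\gamma N_n/2$.

**Step 2: The limit.** Lift $u$ to $\mathbb R^4$ and put
$$v_n(s,y)=N_n^{-1}u(t_n+N_n^{-2}s,\,x_n+N_n^{-1}y),\qquad s\le0.$$
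Locally, $v_n$ is bounded in $L^\infty H^1$ and $\partial_sv_n$ is bounded in $L^\infty H^{-1}$. So a subsequence converges in $C_{\rm loc}((-\infty,0];L^3_{\rm loc})$ to a distributional solution $v$, which is weakly continuous in $\dot H^1(\mathbb R^4)$. The $L^4$ norms of $v_n(s)$ on unit balls are uniformly bounded, so $v_n(s)\to v(s)$ in $\mathcal S'$. The rescalings of $\nabla f$ tend to $0$ in $L^2_{\rm loc}$. Consequently, for $s\le0$,
$$\|\nabla v(s)\|_2\le K,\qquad\sup_{N\ge1}N^{-1}\|\dot P_Nv(s)\|_\infty\le\gamma,\qquad|\dot P_1v(0,0)|\ge\gamma/2.\tag{3.1}$$

**Step 3: The limit is a strong solution.** Recall the refined Sobolev inequality $\|h\|_4^2\lesssim\|\nabla h\|_2\sup_NN^{-1}\|\dot P_Nh\|_\infty$ from [7]. With (3.1) it gives $\|P_{>1}v\|_4^2\lesssim\gamma$, while $P_{\le1}v$ is bounded.

Fix $s_0\le0$ and let $\tilde v$ be the local strong solution [3] with $\tilde v(s_0)=v(s_0)$. On a short relative neighborhood $J$ of $s_0$ in $(-\infty,0]$, continuity in $L^4$ splits $\tilde v$ in the same way. Both nonlinearities lie in $L^\infty L^{4/3}$. So the endpoint Strichartz estimate [15] shows that $h=v-\tilde v$ belongs to $L^\infty L^2\cap L^2L^4$ on $J$, and that in this norm
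$$\|h\|\le(C\gamma+C_{\tilde v}|J|)\|h\|.$$
For small $\gamma$ and $|J|$, we get $v=\tilde v$ on $J$. Thus $v$ is a strong solution on $(-\infty,0]$.

**Step 4: Conclusion.** By Theorem 2.1, $e^{iS\Delta}v(-S)\to v_-$ in $\dot H^1$ as $S\to\infty$. By Lemma 3.1,
$$|[m(D)e^{iS\Delta}v(-S)](0)|\lesssim_{m,u} S^{-1}\qquad\text{for all }m\in C_c^\infty(\mathbb R^4\setminus\{0\}).$$
Hence $v_-=0$, and $v\equiv0$ by the small data theory. This contradicts (3.1). □

*Proof of Theorem 1.1.* Assume $T_+<\infty$.

**Part (i).** Near $T_+$, $u$ is bounded in $H^1$ and $\partial_tu$ is bounded in $H^{-1}$. So $u(t)$ converges to some $u^*$, strongly in $L^2$ and weakly in $H^1$. Proposition 3.2 with $f=u^*$ yields
$$\limsup_{t\to T_+}\|\nabla u(t)\|_2^2\ge\|\nabla W\|_2^2+\|\nabla u^*\|_2^2.$$
Since $M(u^*)=M(u)>0$ and $\mathcal M$ has infinite volume, $\nabla u^*\ne0$. This contradicts the assumption.

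**Part (ii).** By Proposition 3.2 with $f=0$, it is enough to bound $u$ in $H^1$ near $T_+$. We may take $r\le1$. Choose $K<K'<\|\nabla W\|_2$ such that $\|\nabla u(t)\|_{L^2(B(x,r))}\le K$ for all $x$ and all $t$ near $T_+$. By mass conservation, $\|u(t)\|_{L^4(B(x,r))}$ is uniformly bounded.

There are logarithmic cutoffs $\zeta\in C_c^\infty(B(0,r))$, with $0\le\zeta\le1$ and $\zeta=1$ near $0$, whose gradient is arbitrarily small in $L^4$. Applying the sharp Sobolev inequality to $\zeta(\cdot-x)u$, we find $r'>0$ with $\|u(t)\|_{L^4(B(x,r'))}\le C_4K'$ for all $x$.

Take a partition $\sum\zeta_j^2=1$ subordinate to balls of radius $r'$, with $\sum|\nabla\zeta_j|^2$ bounded. Since $C_4^4K'^2<1$,
$$\|u\|_4^4\le C_4^2K'^2\sum_j\|\zeta_ju\|_4^2\le\sum_j\|\nabla(\zeta_ju)\|_2^2\le\|\nabla u\|_2^2+CM(u).$$
Hence $\|\nabla u\|_2^2\le4E(u)+CM(u)$. □

## 4. Trapping near the ground state

Fix an even $\phi$ with $\|\phi\|_{H^5}\le B$, where $B\geq1$. After a phase rotation, $\alpha:=\phi(0)>0$. All functions below are even, and we write $u=\phi+w$.

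The constants are chosen in this order. First, $\delta$ is a small absolute constant, fixed at the end of Section 5, and $A$ satisfies
$$e^{1/\delta}/\log A\le\delta.\tag{4.1}$$
Then $\eta\ll\eta_0$ are small in terms of $\delta,A,B$. Finally $t_0$ is small in terms of all of these and $\phi$.

*The constants in $\lesssim$, $O$ and $C$ are independent of all these parameters. Those in $\lesssim_*$, $O_*$ and $C_*$ may depend on $\delta,A,B$ only.*

### 4.1. Modulation

Let $\mathcal T$ be the set of even $w\in H^1(\mathcal M)$ such that, for some $z=\lambda e^{i\theta}$,
$$\chi w=\frac{e^{i\theta}}\lambda(W+g)\Big(\frac\cdot\lambda\Big)\ \text{ on }\mathbb R^4,\qquad\langle ig,\chi_Ak\rangle=0\ \text{ for all }k\in\mathcal K,\tag{4.2}$$
and
$$d:=\|\nabla g\|_2+\|\chi^cw\|_{H^1}+\|w\|_2<\eta_0.$$
The form $\langle ik,\chi_Ak'\rangle$ on $\mathcal K$ has determinant $\ell(A)^2\neq0$. By the implicit function theorem, $\mathcal T$ is open, $z$ is unique and continuous in $w$, and $z$ is $C^1$ along solutions.

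On $\mathcal T$ we have
$$\lambda\lesssim\|w\|_2\le d,\qquad\|w-\chi W_z\|_{H^1}\lesssim d,\qquad\|w\|_{L^4(|x|\le\lambda)}\gtrsim1.\tag{4.3}$$
For the first and third bounds, restrict (4.2) to $|x|\le\lambda$. For the second, write $w=\chi^2w+(\chi^c)^2w$. We will use two further properties.

**(P1)** *If $w_n\in\mathcal T$, $w_n\rightharpoonup w$ in $H^1$, $d(w_n)\le\eta_0/2$ and $\liminf\lambda_n>0$, then $w\in\mathcal T$, $z_n\to z$, $g_n\rightharpoonup g$ and $d(w)\le\liminf d(w_n)$. Moreover, $\lambda$ is bounded below on subsets of $\mathcal T$ that are precompact in $H^1$.*

This follows from the uniqueness of $z$ and from (4.3).

**(P2)** *If $w(t)\in\mathcal T$ and $\lambda(t)\ge\lambda_0$, then Lemma 2.4 applies at time $t$, with $N$ and $\tau$ depending only on $\lambda_0$ and $B$. If also $|t'-t|\le\tau$ and $w(t')\in\mathcal T$, then $\lambda(t')\ge c(\lambda_0,B)>0$.*

To see this, take $\gamma$ to be a small absolute constant and $\eta_0\ll\gamma'$. The first claim follows from the second bound in (4.3). Then $w(t')$ is the sum of a function bounded by $C_*N$ and a function of $L^4$ norm $O(\gamma)$. The third bound in (4.3) gives the second claim.

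Along a solution with $w\in\mathcal T$, let $ds=\lambda^{-2}dt$. Then
$$ig_s=\mathcal Lg-\mathcal N(g)-F(g)-f+\theta_s(W+g)+i\frac{\lambda_s}\lambda\Lambda(W+g),\tag{4.4}$$
where $f(y)=e^{-i\theta}\lambda^3H(\lambda y)$ and
$$H=\chi\big(F(\phi+w)+\Delta\phi\big)-F(\chi w)-[\Delta,\chi]w.$$
Since $H^5\subset C^2$,
$$H=2|w|^2\phi+w^2\bar\phi+O_*(1+|w|)\quad\text{for }|x|\le1,\qquad\|H\|_{4/3}\lesssim_*1.\tag{4.5}$$
Thus $\|f\|_{L^2(|y|\le1/\lambda)}\lesssim_*\lambda$ and $\|f\|_{4/3}\lesssim_*1$. In particular, the pairing of $f$ with a fixed Schwartz function is $O_*(\lambda)$.

Write $g=g^\perp+k$, with $k\in\mathcal K$ and $\|\nabla g^\perp\|_2=\rho=\rho(g)$. Put $\mathrm{Mod}=|\theta_s|+|\lambda_s/\lambda|$.

**Lemma 4.1.** *As long as $w\in\mathcal T$,*
$$\|\nabla k\|_2+\|\nabla g\|_2\lesssim\frac{A\rho}{\log A},\qquad\int_{|y|\ge A}|\nabla g|^2+\frac{|g|^2}{|y|^2}\,dy\lesssim\rho^2,\tag{4.6}$$
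$$\mathrm{Mod}\le\frac{C\rho}{A\log A}+C_*(\rho^2+\lambda),\tag{4.7}$$
$$|\partial_sa_\pm\mp\nu a_\pm|\lesssim_*d^2+\lambda.\tag{4.8}$$

*Proof of Lemma 4.1.* Let $k'\in\mathcal K$ with $\|\nabla k'\|_2\lesssim1$, and let $r\ge1$. Then $\|\chi_rk'\|_{4/3}\lesssim r$ and $\|\nabla((1-\chi_r)k')\|_2\lesssim1/r$. Hence
$$|\langle ig^\perp,\chi_rk'\rangle|\lesssim r\rho,\qquad|\langle\mathcal Lg,\chi_rk'\rangle|=|\langle\mathcal Lg^\perp,(1-\chi_r)k'\rangle|\lesssim\rho/r.\tag{4.9}$$
The orthogonality in (4.2) now gives $\ell(A)\|\nabla k\|_2\lesssim A\rho$. In the exterior integral, $k$ contributes $O(A^{-2}\|\nabla k\|_2^2)$, and $g^\perp$ contributes $O(\rho^2)$ by Hardy's inequality. This proves (4.6).

Pairing (4.4) with $\chi_A\Lambda W$ and $i\chi_AW$ gives
$$\ell(A)\,\mathrm{Mod}\le C\rho/A+C_*(\rho^2+\lambda+d\,\mathrm{Mod}),$$
which is (4.7). For (4.8), pair (4.4) with $i\mathcal L\mathcal Y_\mp$ and use that $a_\pm$ vanish on $\mathcal K$. □

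### 4.2. Energy estimates

Let $\psi=-\Delta\phi-F(\phi)\in H^3$.

**Lemma 4.2.** *For $w\in\mathcal T$, the quantity $\mathcal E=E(\phi+w)-E(\phi)-E(W)$ satisfies*
$$\mathcal E=\tfrac12\mathcal Q(g)+\tfrac12\|\nabla(\chi^cw)\|_2^2-\kappa\alpha\operatorname{Re}z+\langle\psi,w\rangle+O_*(d^3+d\|w\|_2),\tag{4.10}$$
$$d^2\lesssim_*a_+^2+a_-^2+\|w\|_2+|\mathcal E|.\tag{4.11}$$
*Along a solution with $w\in\mathcal T$,*
$$\Big|\frac d{dt}\|w\|_2\Big|\lesssim_*1,\qquad\Big|\frac d{dt}\langle\psi,w\rangle\Big|\lesssim_*\|w\|_2.\tag{4.12}$$

*Proof of Lemma 4.2.* Expanding the energy gives
$$E(\phi+w)=E(\phi)+\langle\psi,w\rangle+E(w)-\langle F(w),\phi\rangle+O_*(\|w\|_2^2).$$
Since $\chi^2+(\chi^c)^2=1$ and $\|w\|_{L^4(|x|\ge1)}\lesssim d$,
$$E(w)=E(\chi w)+\tfrac12\|\nabla(\chi^cw)\|_2^2+O(d^4+\|w\|_2^2),\qquad E(\chi w)=E(W)+\tfrac12\mathcal Q(g)+O(d^3).$$
We also have $\int F(W_z)=\kappa z$, $\int|x||W_z|^3\lesssim\lambda^2$ and $\|W_z^2\|_{4/3}\lesssim\lambda$. These give
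$$\langle F(w),\phi\rangle=\kappa\alpha\operatorname{Re}z+O_*(\lambda^2+\lambda d+d^3).$$
This proves (4.10). Then (4.11) follows from (2.2), (4.3) and (4.6).

Finally, $iw_t=\psi-\Delta w-(F(\phi+w)-F(\phi))$. Pair this with $iw$ and with $i\psi$. Using $\langle iw,F(w)\rangle=\langle i\psi,\psi\rangle=0$ and $\|w\|_3^3\le\|w\|_2\|w\|_4^2$, we obtain (4.12). □

### 4.3. A trapping lemma

Define
$$\mu(t)=\frac{\alpha t}{2|\log t|}\quad(t<1),\qquad\qquad b(t)=\min(t^{3/4},\eta).$$
Let $T_*=\infty$ if $\|\phi\|_2\le\eta^2$, and $T_*=\eta^{4/3}$ otherwise. We take $t_0<\eta^{4/3}$.

The functionals $a_\pm$ and the two functionals in (4.2) are linearly independent. So there is an even $\Psi\in C_c^\infty(\mathbb R^4)$ that satisfies the orthogonality conditions and has $a_+(\Psi)=1$, $a_-(\Psi)=0$. At a small time $\sigma\in(0,t_0)$ we prescribe
$$w(\sigma)=\chi_{1/2}W_{i\mu(\sigma)}+\frac{ia}{\mu(\sigma)}\Psi\Big(\frac\cdot{\mu(\sigma)}\Big),\qquad a\in\mathbb R.\tag{4.13}$$
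Then $z(\sigma)=i\mu(\sigma)$. The numbers $a_+(\sigma)-a$ and $a_-(\sigma)$ are independent of $a$ and of size $O(\mu(\sigma))$. Let $a$ range over the interval $\mathcal I$ on which $|a_+(\sigma)|\le b(\sigma)$. For small $\sigma$,
$$\|w(\sigma)\|_2\le\sigma,\qquad d(\sigma)\lesssim_*\sigma^{3/4},\qquad|\mathcal E|\lesssim_*\sigma.\tag{4.14}$$

For $T\le T_*$, call the solution with data (4.13) *trapped* on $[\sigma,T]$ if it exists there with $w\in\mathcal T$ and $|a_+|\le b$.

**Lemma 4.3.** *A trapped solution satisfies*
$$|a_-|\le b,\qquad\lambda+\|w\|_2+d^2\lesssim_*b^{4/3}.\tag{4.15}$$
*If $|a_+(t)|=b(t)$, then $|a_+|>b$ immediately after $t$.*

*Proof of Lemma 4.3.* By (4.12), $\|w\|_2\lesssim_*t$. By mass conservation, $\|w\|_2\le2\|\phi\|_2+\sigma$. For either value of $T_*$, this gives $\lambda\lesssim\|w\|_2\lesssim_*b^{4/3}$.

As long as $|a_-|\le b$, (4.11) gives $d^2\lesssim_*b^{4/3}$. For small $\eta$, the error in (4.8) is then at most $\nu b/4$. So $|a_-|$ is strictly decreasing whenever it equals $b$. Since $b$ is nondecreasing, $|a_-|$ never reaches $b$.

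When $|a_+|=b$, we get $\partial_s|a_+|\ge3\nu b/4$. The right derivative of $b$ with respect to $s$ vanishes for $t\ge\eta^{4/3}$. For smaller $t$ it is at most $\lambda^2b/t\lesssim_*tb\ll b$. □

In particular $d\le\eta_0/2$. By (P1), within its lifespan and before $T_*$, a solution can cease to be trapped only through $|a_+|=b$.

## 5. Dynamics of the bubble

Let $\xi(t)=|\log t|^{-1/2}$.

**Proposition 5.1.** *Let $t_0$ be small enough, independently of $\sigma$ and $a$. If the solution is trapped on $[\sigma,T]$ with $T\le t_0$, then $|z-i\mu|\lesssim_*\xi\mu$ on $[\sigma,T]$.*

*Proof of Proposition 5.1.* By continuity, it suffices to assume
$$\operatorname{Re}z\le\xi\mu,\qquad\tfrac12\mu\le\operatorname{Im}z\le2\mu\qquad\text{on }[\sigma,T],\tag{5.1}$$
and to deduce that these inequalities are strict and that the conclusion holds.

**Step 1: Energy.** By (4.15), $d\lesssim_*t^{1/2}$, $\|w\|_2\lesssim_*t$ and $a_\pm^2\le t^{3/2}$. Subtract (4.10) at time $\sigma$ from (4.10) at time $t$. By (4.12), $\langle\psi,w(t)-w(\sigma)\rangle=O_*(t^2)$. Using (2.2), (4.14) and $\operatorname{Re}z(\sigma)=0$, we find
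$$c\rho^2\le2\kappa\alpha\operatorname{Re}z+C_*t^{3/2}.$$
Together with (5.1), this gives
$$|\operatorname{Re}z|\le\xi\mu,\qquad\rho^2\lesssim\alpha\xi\mu,\qquad|e^{i\theta}-i|\lesssim\xi.\tag{5.2}$$

Now fix $J=[\tau,\tau']\subset[\sigma,T]$ with $\tau'\le2\tau$. Until the end of Step 5, $\mu$ and $\xi$ without an argument stand for $\mu(\tau)$ and $\xi(\tau)$. Put $\bar\rho=(\alpha\xi\mu)^{1/2}$. Lemma 4.1 shows that on $J$,
$$\lambda\simeq\mu,\qquad\rho\lesssim\bar\rho,\qquad\mathrm{Mod}+\mu|\dot z|\lesssim\frac{\bar\rho}{A\log A}.\tag{5.3}$$
Since $t_0$ is small, any error bounded by a positive power of $\tau$ is at most $\delta\alpha\xi$, even if its constant depends on $A$ and $\phi$.

**Step 2: A virial inequality.** We claim the one-sided bound
$$\int_J\lambda^{-1}\langle\mathcal N(g),\Lambda W\rangle\,dt\le C\delta\alpha\xi\tau.\tag{5.4}$$

Let $\beta(y)=\beta_0(\delta\log(|y|/A))$, where $\beta_0:\mathbb R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Then $|y||\nabla\beta|+|y|^2|\nabla^2\beta|\lesssim\delta$. Set
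$$D=\beta(\Lambda+1)\beta,\qquad V=\tfrac12\langle ig,Dg\rangle,\qquad h=\beta g.$$
The operator $D$ is antisymmetric, and $|V|\lesssim_*\rho^2$. Since $u\in L^6_{t,x}$, we have $ih_s+\Delta h\in L^2_{s,y}$. Mollification therefore justifies $V_s=\langle ig_s,Dg\rangle$ and the integrations by parts below. We insert (4.4) and estimate each term.

For the linear term, integration by parts gives
$$\langle\mathcal Lh,\Lambda h\rangle=\int W\Lambda W\,\big(3(\operatorname{Re}h)^2+(\operatorname{Im}h)^2\big)=\langle\mathcal N(h),\Lambda W\rangle.$$
Hence
$$\langle\mathcal Lg,Dg\rangle=\mathcal Q(h)+\langle\mathcal N(h),\Lambda W\rangle+\langle[\Delta,\beta]g,(\Lambda+1)h\rangle.$$
By the exterior bound in (4.6), the last term is $O(\delta\rho^2)$. The same bound gives
$$\langle\mathcal N(h)-\mathcal N(g),\Lambda W\rangle=O(A^{-2}\rho^2),\qquad a_\pm(h)=a_\pm(g)+O(\rho/A).$$
Applying (2.2) to $h$, we obtain
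$$\langle\mathcal Lg,Dg\rangle\ge\langle\mathcal N(g),\Lambda W\rangle-C(\delta\rho^2+b^2).$$

For the terms $\theta_sW$ and $i\frac{\lambda_s}\lambda\Lambda W$, the identity $(\Lambda+1)W=2W^2$ gives
$$|DW|+|D\Lambda W|\lesssim W^2+\delta|y|^{-2}\mathbf 1_{A\le|y|\le e^{1/\delta}A}.$$
The integral of this function against $|g^\perp|$ is $O(e^{1/\delta}A\rho)$. Its integral against $|k|$ is $O(\|\nabla k\|_2)$. By (4.6), (5.3) and (4.1), these terms contribute $O(\delta\bar\rho^2)$.

The remaining terms are $O_*(\rho^3+\lambda\rho+\mathrm{Mod}\,\rho^2)$, because $\beta$ has compact support and $\langle F(g),Dg\rangle=\frac14\int\operatorname{div}(\beta^2y)|g|^4$. Altogether,
$$\langle\mathcal N(g),\Lambda W\rangle\le V_s+C\delta\bar\rho^2.$$
Now $\lambda^{-1}V_s=\frac d{dt}(\lambda V)-\dot\lambda V$, with $|\lambda V|\lesssim_*\tau^2$ and $|\dot\lambda V|\lesssim_*\tau^{1/2}$. Since $\bar\rho^2/\mu=\alpha\xi$, this proves (5.4).

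**Step 3: The equation for $z$.** Fix $v\in\mathbb C$ with $|v|=1$. Let $T_v$ be the derivative of $z\mapsto W_z$ in the direction $v$. If $e^{-i\theta}v=v_1+iv_2$, then
$$T_v=e^{i\theta}\lambda^{-2}k_v(\cdot/\lambda),\qquad k_v=-v_1\Lambda W+v_2\,iW\in\mathcal K.$$
For a constant $R\in[A\mu,\sqrt\tau]$, put $G=\chi w-W_z$ and
$$p_v=\langle iG,\chi_RT_v\rangle=\lambda\langle ig,\chi_{R/\lambda}k_v\rangle.$$
By (4.6) and (4.9),
$$|p_v|\lesssim\rho R+\lambda\frac{A\rho}{\log A}\log\frac R\lambda\lesssim\bar\rho R.\tag{5.5}$$
We claim that on $J$,
$$\ell\Big(\frac R\lambda\Big)\operatorname{Re}(i\dot z\bar v)+\dot p_v=-\kappa\alpha\operatorname{Re}v-\frac{\langle\mathcal N(g),k_v\rangle}\lambda+O\Big(\frac{\bar\rho}R+\frac{\alpha\mu^2}{R^2}+\delta\alpha\xi\Big).\tag{5.6}$$

Indeed, $\langle i\partial_tW_z,\chi_RT_v\rangle=\ell(R/\lambda)\operatorname{Re}(i\dot z\bar v)$. So the left side of (5.6) equals
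$$\lambda^{-1}\langle\mathcal Lg-\mathcal N(g)-F(g),\chi_{R/\lambda}k_v\rangle+\langle iG,\chi_R\partial_tT_v\rangle-\langle H,\chi_RT_v\rangle.$$

In the first bracket, the linear term is $O(\bar\rho/R)$ by (4.9), and the cubic term is $O_*(\bar\rho^3/\mu)$. Removing the cutoff from the quadratic term costs $O_*(\alpha\xi\mu^2/R^2)$.

For the second bracket, the explicit formula for $W_z$ gives $|\partial_tT_v|\lesssim|\dot z|\lambda^{-3}W^2(\cdot/\lambda)$. So this term is $O(|\dot z|\|\nabla g\|_2)=O(\alpha\xi/\log^2A)$.

For the third bracket, differentiating $\int F(W_z)=\kappa z$ gives
$$\langle\alpha(2|W_z|^2+W_z^2),T_v\rangle=\kappa\alpha\operatorname{Re}v.$$
Inserting $\chi_R$ changes this by $O(\alpha\mu^2/R^2)$. By (4.5) and Hardy's inequality, the rest of $\langle H,\chi_RT_v\rangle$ is at most
$$C_*\int_{|x|\le2R}\frac{|x||W_z|^2+|W_z||G|+|G|^2+|W_z|+1}{\lambda^2+|x|^2}\,dx\lesssim_*d+\lambda|\log\lambda|+R^2\lesssim_*\tau^{1/2}.$$
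This proves (5.6). We also record that
$$\lambda^{-1}|\langle\mathcal N(g),k'\rangle|\lesssim_*\alpha\xi\|\nabla k'\|_2\qquad\text{for }k'\in\mathcal K.\tag{5.7}$$

**Step 4: Freezing the logarithm.** For $[t,t+h]\subset J$ and $R\in[A\mu,\sqrt\tau]$, let
$$\mathcal R=\int_t^{t+h}\Big(\ell\Big(\frac R{\lambda(t')}\Big)-\ell\Big(\frac R{\lambda(t)}\Big)\Big)\dot z(t')\,dt'.$$
We claim that
$$|\mathcal R|\lesssim\frac{\alpha\xi h}{\log A}.\tag{5.8}$$

Let $\omega(h)=\sup\{|z(t+h)-z(t)|:[t,t+h]\subset J\}$ and $h_j=2^{-j}h$. By (2.1) and (5.3), an increment of $\ell(R/\lambda)$ is at most $C\mu^{-1}$ times the corresponding increment of $z$. So the left Riemann–Stieltjes sums for $\int\ell(R/\lambda)\,dz$ with meshes $h_{j-1}$ and $h_j$ differ by $O(2^j\mu^{-1}\omega(h_j)^2)$. These sums converge to the integral, since $z\in C^1$. Hence
$$|\mathcal R|\lesssim\frac h\mu\sum_{j\ge1}\frac{\omega(h_j)^2}{h_j}.\tag{5.9}$$
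By (5.3), the terms with $h_j<A^2\mu^2$ add up to $O(\bar\rho^2/\log^2A)$.

For the larger scales we prove, with an absolute constant $C_1$, that
$$\omega(h)\le C_1\frac{\bar\rho\sqrt h+\alpha h}{\log(\sqrt h/\mu)}\qquad\text{for }A^2\mu^2\le h\le|J|.\tag{5.10}$$
We use induction on the number of $j\ge1$ with $h_j\ge A^2\mu^2$. Suppose (5.10) holds for these $h_j$. Their contribution to the sum in (5.9) is at most
$$2C_1^2\sum_{h_j\geq A^2\mu^2}\frac{\bar\rho^2+\alpha^2h_j}{\log^2(\sqrt{h_j}/\mu)}\lesssim C_1^2\Big(\frac{\bar\rho^2}{\log A}+\frac{\alpha^2\tau}{|\log\tau|^2}\Big)\lesssim\frac{C_1^2\bar\rho^2}{\log A}.$$
Here we summed the terms $\alpha^2h_j$ separately over $h_j\ge\tau^{3/2}$ and $h_j<\tau^{3/2}$, and then used $\alpha^2\tau/|\log\tau|^2=2\xi\bar\rho^2$. Therefore
$$|\mathcal R|\le C(1+C_1^2)\frac{\alpha\xi h}{\log A}\le\alpha h,\tag{5.11}$$
where the second inequality holds once $t_0$ is small in terms of $C_1$.

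Now integrate (5.6) over $[t,t+h]$ with $R=\sqrt h$, for $v=1$ and $v=i$. Using (5.5), (5.7) and (5.11), we get
$$\log(\sqrt h/\mu)\,|z(t+h)-z(t)|\le C(\bar\rho\sqrt h+\alpha h),$$
with $C$ independent of $C_1$. Taking $C_1=C$ closes the induction. Then (5.8) follows from (5.11).

**Step 5: Closing the bootstrap.** Take $R=\sqrt\tau$. By (2.1),
$$\ell_0:=\ell(R/\lambda(\tau))=2\kappa|\log\tau|\,(1+O(\xi)).$$
Note also that $\bar\rho\sqrt\tau\le\alpha\xi^{3/2}\tau$. Integrating (5.6) over $J$ and using (5.5) and (5.8), we obtain
$$\ell_0\operatorname{Re}\big(i(z(\tau')-z(\tau))\bar v\big)=-\kappa\alpha(\tau'-\tau)\operatorname{Re}v-\int_J\frac{\langle\mathcal N(g),k_v\rangle}\lambda\,dt+O(\delta\alpha\xi\tau).$$

For $v=i$, (5.2) gives $\|\nabla(k_i+\Lambda W)\|_2\lesssim\xi$. So (5.4) and (5.7) yield
$$\operatorname{Re}z(\tau')-\operatorname{Re}z(\tau)\le C_2\delta\,\xi\mu,$$
with an absolute constant $C_2$. For $v=1$, (5.7) yields
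$$\operatorname{Im}z(\tau')-\operatorname{Im}z(\tau)=\mu(\tau')-\mu(\tau)+O_*(\xi\mu).$$

Sum these over the intervals $[2^j\sigma,\min(2^{j+1}\sigma,t)]$. The function $\xi\mu$ at least doubles when its argument doubles, and $z(\sigma)=i\mu(\sigma)$. Hence
$$\operatorname{Re}z(t)\le2C_2\delta\,\xi(t)\mu(t),\qquad|\operatorname{Im}z(t)-\mu(t)|\lesssim_*\xi(t)\mu(t).$$
Fix $\delta\le1/(4C_2)$. Then the inequalities (5.1) are strict, and the proposition follows in view of (5.2). □

## 6. Blow-up solutions

**Lemma 6.1** (Shooting). *Let $\sigma$ be small.*

**Part (i)** *For some $a\in\mathcal I$, the solution is trapped on $[\sigma,t_0]$ and $a_+(t_0)=b(t_0)/2$.*

**Part (ii)** *If $\|\phi\|_2\le\eta^2$, then for some $a\in\mathcal I$ the solution exists beyond $t_0$ and is trapped throughout its forward lifespan.*

*Proof of Lemma 6.1.* Let $T_a$ be the first time before $T_*$ at which $|a_+|=b$. Put $T_a=\infty$ if there is no such time in the lifespan. By Lemma 4.3 and continuous dependence, the set $\{T_a<\infty\}$ is relatively open in $\mathcal I$. On it, $T_a$ and the sign of $a_+(T_a)$ are continuous. It contains both endpoints of $\mathcal I$, with opposite signs.

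By Proposition 5.1 and (P2), every solution exists up to and including time $\min(T_a,t_0)$. So the function $a\mapsto(a_+/b)(\min(T_a,t_0))$ is continuous and takes the values $\pm1$. It therefore takes the value $1/2$, which gives Part (i).

Since $\mathcal I$ is connected, $T_a=\infty$ for some $a$. When $T_*=\infty$, this gives Part (ii). □

*Proofs of Theorem 1.3 and Theorem 1.2.* Let $\sigma_n\to0$, and let $u_n=\phi+w_n$ be given by one of the two parts of Lemma 6.1. Put $J=(0,t_0]$ for Part (i) and $J=(0,\infty)$ for Part (ii).

The $u_n$ are bounded in $H^1$ on $[\sigma_n,t_0]$, and $u_n(\sigma_n)\to\phi$ in $L^2$. If $\zeta$ is a smooth cutoff to $\{|x_1|\ge1\}$, then $\frac d{dt}\int\zeta(x_1/R)|u_n|^2=O_*(1/R)$. So the mass of $u_n(t_0)$ is tight. Along a subsequence, $u_n(t_0)$ converges strongly in $L^2$ and weakly in $H^1$. Let $u=\phi+w$ be the solution that equals this limit at $t_0$, and let $I$ be its maximal lifespan.

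Call $t\in I\cap J$ *good* if $u_n(t)$ is defined for large $n$, $u_n(t)\to u(t)$ in $L^2$, and $\liminf\lambda_n(t)>0$. The time $t_0$ is good by Proposition 5.1. At a good time, (P1) gives $w(t)\in\mathcal T$ and $z_n(t)\to z(t)$.

Let $J'\subset I\cap J$ be a compact interval containing $t_0$. By (P1), $\lambda(t)$ is bounded below over the good times of $J'$. By (P2) and Lemma 2.4, there is then $\tau>0$ such that every time of $J'$ within $\tau$ of a good time of $J'$ is good. Hence all of $I\cap J$ is good.

It follows that $u$ satisfies (4.15) on $I\cap J$, and the conclusion of Proposition 5.1 on $I\cap(0,t_0]$. By (P2), $(0,t_0]\subset I$. Since $\lambda(t)\to0$ as $t\downarrow0$, (P1) shows that $T_-=0$. With (4.3), this proves Theorem 1.3. Letting $t\downarrow0$, we also find
$$M(u)=M(\phi),\qquad E(u)=E(\phi)+E(W).\tag{6.1}$$

For Theorem 1.2, take $B=1$ and $\|\phi\|_{H^5}\le\eta^2$, and use Part (ii) of Lemma 6.1. Then $I\subset J$. So (4.3) and (4.15) give
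$$\|\nabla u(t)\|_2\le\|\nabla W\|_2+C_*\eta^{2/3}\qquad\text{for all }t\in I.$$
For small $\eta$, the solution $\overline{u(t_0-t)}$ has the required properties. □

*Proof of Corollary 1.4.* **Part (i).** If $\|u(t)\|_{H^1_*}<\|\nabla W\|_2$ throughout the lifespan, then Theorem 1.1 applies. Otherwise some $f=u(t_1)$ has $\|f\|_{H^1_*}=\|\nabla W\|_2$. The energy condition then forces $\|f\|_4^4\ge\|\nabla W\|_2^2$. So $f$ gives equality in $\|f\|_4\le C_4\|f\|_{H^1_*}$, and it solves $-\Delta f+c_*f=F(f)$. By elliptic regularity and uniqueness, $u=e^{ic_*(t-t_1)}f$, which is global.

**Part (ii).** Take the line soliton $\phi(x)=\sqrt2\,\gamma\operatorname{sech}(\gamma x_1)$, with $\gamma>0$ small. Then
$$\|\phi\|_{H^5}\lesssim\gamma^{1/2},\qquad E(\phi)=-\tfrac23(2\pi)^3\gamma^3<0.$$
We may take $B=1$, so all constants below are absolute. Let $u$ be the limit solution obtained from Part (i) of Lemma 6.1. By (6.1), $E(u)<E(W)$, $M(u)\lesssim\gamma$ and $\mathcal E=0$. At time $t_0$,
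$$a_+=\tfrac12t_0^{3/4},\qquad|a_-|\le t_0^{3/4},\qquad\|w\|_2\lesssim t_0.$$

We now follow the unstable mode, as in the ejection lemma of [24]. Fix a small absolute constant $\vartheta$, and take $t_0$ so small that $t_0^{3/4}\le\vartheta^3$. Let $[t_0,t_1)$ be the largest subinterval of $[t_0,2t_0)\cap I$ on which
$$w\in\mathcal T,\qquad\tfrac14t_0^{3/4}<a_+<\vartheta,\qquad|a_-|<4a_+.$$
On this interval, Lemma 4.2 gives $\|w\|_2\lesssim t_0$ and $d^2\lesssim a_+^2+t_0$. So (4.8) yields
$$\partial_sa_+\ge\tfrac\nu2a_+,\qquad|a_-|\le t_0^{3/4}+C(a_+^2+t_0)\le3a_+.$$
The interval therefore has length $O(|\log t_0|)$ in the variable $s$, and
$$\int\mathrm{Mod}\,ds\lesssim\vartheta+t_0^{1/2}|\log t_0|\lesssim1.$$
Thus $\lambda\simeq\lambda(t_0)$ and $t_1-t_0\lesssim t_0^2|\log t_0|\ll t_0$. By (P1) and (P2), $t_1\in I$ and $w(t_1)\in\mathcal T$. The only remaining possibility is $a_+(t_1)=\vartheta$.

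At time $t_1$ we have $|a_-|\lesssim\vartheta^2$ and $d\lesssim\vartheta$, and (4.10) gives $\mathcal Q(g)\le C\vartheta^3$. By (2.2), $\rho(g')\lesssim\vartheta^{3/2}$. Since $W$ is orthogonal to $\mathcal K$,
$$\|\nabla w\|_2^2\le\|\nabla(W+g)\|_2^2+d^2=\|\nabla W\|_2^2+2\vartheta\langle\nabla W,\nabla\mathcal Y_+\rangle+O(\vartheta^{3/2})\le\|\nabla W\|_2^2-c\vartheta.$$
The gap $c\vartheta$ does not depend on $\gamma$. For small $\gamma$, we conclude that $\|u(t_1)\|_{H^1_*}<\|\nabla W\|_2$ and $M(u)<\varepsilon$. The datum $u_0=\overline{u(t_1)}$ has the stated properties, and its solution blows up at time $t_1$. □

**Remark 6.2.** The proofs of Theorems 1.2 and 1.3 use the global geometry of $\mathcal M$ only through the local theory (continuous dependence, the $L^6_{t,x}$ bound and Lemma 2.4) and the tightness of mass. On $\mathbb R^4$ the local theory is that of [3]. Lemma 2.4 holds there with $L^\infty H^1$ in place of $X^1$, and its difference estimate follows from the endpoint Strichartz estimate as in Step 3 of Proposition 3.2. Tightness follows with a cutoff in $|x|$. Hence both theorems hold for $H^1(\mathbb R^4)$ solutions.
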